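\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage{fullpage}
\usepackage{lmodern}
\usepackage[T1]{fontenc}

\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{A note on the last augmentations in matroid intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two matroids of rank at most $r$ on the same $n$ elements are given by independence oracles. We show that a largest common independent set can be found deterministically with $O(nr^{2/3}\log^5 r)$ oracle calls. The best earlier bounds were $\tilde O(nr^{3/4})$ for randomized algorithms and $\tilde O(nr^{5/6})$ for deterministic ones.
\end{abstract}

\section{Introduction}

Let $(E,\I_1)$ and $(E,\I_2)$ be matroids with rank functions $r_1,r_2$. Write $n=|E|$ and $r=\max\{r_1(E),r_2(E)\}$, and assume $r\ge2$. Matroid intersection asks for a set in $\I_1\cap\I_2$ of the largest possible size, which we denote by $p$. A \emph{query} asks whether a given set belongs to $\I_1$ or to $\I_2$, and we measure an algorithm by its number of queries. In all bounds below $r$ can be replaced by $p+2$: greedily find a maximal common independent set, and truncate both matroids to twice its size.

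Fix $S\in\I_1\cap\I_2$. For $u\in S$ and $v\notin S$, the exchange graph $D(S)$ contains the arc $(u,v)$ when $S-u+v\in\I_1$ and the arc $(v,u)$ when $S-u+v\in\I_2$. An element $v\notin S$ is a \emph{source} if $S+v\in\I_1$ and a \emph{sink} if $S+v\in\I_2$. An \emph{augmenting path} leads from a source to a sink. It is \emph{chordless} if no proper subsequence of it is an augmenting path. For a chordless $P$, the set $S\Delta P$ is a common independent set of size $|S|+1$~\cite{Cunningham86}. Cunningham's algorithm augments along shortest paths, whose length obeys the following bound.

\begin{lemma}[\cite{Cunningham86}]\label{lem:short}
If $|S|<p$, then some augmenting path has length at most $2|S|/(p-|S|)+2$.
\end{lemma}

Nguy\~{\^e}n~\cite{Nguyen19} and, independently, Chakrabarty, Lee, Sidford, Singla and Wong~\cite{CLSSW19} implemented this algorithm with $\tilde O(nr)$ queries. Blikstad, van den Brand, Mukhopadhyay and Nanongkai~\cite{BBMN21} obtained the first subquadratic bound with a scheme in three stages: run an approximation algorithm, continue along shortest paths while they are short, and find the last few paths by a separate search. Their search takes $\tilde O(n\sqrt r)$ queries per path with randomization and $\tilde O(nr^{2/3})$ without. Blikstad~\cite{Blikstad21} improved the first stage and reached $\tilde O(nr^{3/4})$ randomized and $\tilde O(nr^{5/6})$ deterministic queries in total. These have remained the best bounds (see~\cite{EN26}). Blikstad and Tu~\cite{BT25} improved the first stage further and pointed out that the third stage is now the obstacle. For the first two stages we use the following known results.

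\begin{lemma}[Huang and Kobayashi~\cite{HK26}]\label{lem:approx}
For every $\varepsilon>0$, a common independent set of size at least $(1-\varepsilon)p$ can be found deterministically with $O(n\varepsilon^{-2}\log r)$ queries.
\end{lemma}

\begin{lemma}[{\cite[Section 5]{CLSSW19}, in the form used in \cite[Section 4]{BBMN21}}]\label{lem:middle}
Let $p-|S|\le k$ and $d\ge1$. With $O(n(d+k)\log r)$ queries, one can deterministically augment $S$ until no augmenting path of length at most $d$ remains.
\end{lemma}

We improve the third stage by letting successive searches share information. This gives the following two results.

\begin{theorem}\label{thm:last}
Given an integer $k\ge1$ and a common independent set $S$ with $p-|S|\le k$, a maximum common independent set can be found deterministically with $O\bigl(n(\sqrt{rk}+kr^{1/3})\log^5r\bigr)$ queries.
\end{theorem}

\begin{theorem}\label{thm:main}
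Matroid intersection can be solved deterministically with $O(nr^{2/3}\log^5r)$ queries.
\end{theorem}

Apart from the queries, the algorithm runs in polynomial time. Its search also finds a single augmenting path deterministically with $\tilde O(n\sqrt r)$ queries, which previously required randomization.

The main idea is the following. The exchange graph changes with every augmentation, but the value $r_1(E\setminus Y)+r_2(Y)$ of a cut $Y$ does not. A slow search passes through many cuts of small value. We store some of them, and they divide $E$ into cells. Later searches do most of their work inside single cells, and submodularity limits how often they have to move between cells.

Inside a cell we separate elements with many unreached out-neighbors from those with few. This idea is from~\cite{BBMN21}, where it is applied on the other side of the graph. We make it deterministic by a greedy load balancing rule; a similar balancing problem is solved by random resampling in~\cite{BSS22}. Hierarchies of sparse cuts have been used to guide augmenting paths for maximum flow~\cite{BBST24}.

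Theorem~\ref{thm:main} falls short of $\tilde O(n\sqrt r)$, the bound known for the stronger rank oracle~\cite{CLSSW19}. We do not know whether independence queries can match that bound. Halving the deficit $k=p-|S|$ by the best of the three methods above costs $\tilde O(n)\cdot\min\{(r/k)^2,\ k+r/k,\ \sqrt{rk}+kr^{1/3}\}$ queries. This minimum has order $r^{2/3}$ both at $k=r^{2/3}$ and at $k=r^{1/3}$, so a better exponent needs progress at both points.

\section{Implementation of the search}

This section describes the algorithm of Theorem~\ref{thm:last}. It runs a sequence of searches, each of which either augments $S$ or proves that $S$ is maximum. The parameters are
\[
H=\min\{k,\lceil r^{1/3}\rceil\},\qquad m=n/H,\qquad h=\bigl\lceil n/\sqrt{rH}\,\bigr\rceil,\qquad L=\lfloor\log_2(2r)\rfloor .
\]
Put $\tau=\sqrt{r/H}$. Since $H\le r\le n$, we have $\tau\ge1$, $m/h\le\tau$ and $rh\le2n\tau$.

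Let $v\notin S$ and $\emptyset\ne W\subseteq S$. Then $v$ has an in-neighbor in $W$ exactly when $(S\setminus W)+v\in\I_1$, and it has an out-neighbor in $W$ exactly when $(S\setminus W)+v\in\I_2$. So one query tests for such a neighbor, and binary search finds one with $O(\log r)$ queries~\cite{Nguyen19,CLSSW19}.

A search maintains a set $Y$ of reached elements. It begins by computing the sources and the sinks, and it lets $Y$ be the set of sources. Every element added later has an in-neighbor in $Y$, which is recorded as its predecessor. The search stops as soon as $Y$ contains a sink.

\paragraph{Trees of cuts.} Define the \emph{slack} of a set $X\subseteq E$ by
\[
\delta(X)=r_1(E\setminus X)+r_2(X)-|S|.
\]
The greedy algorithm computes it with $O(n)$ queries. Every common independent set has size at most $r_1(E\setminus X)+r_2(X)$. Hence $0\le\delta(X)\le2r$, and $\delta(X)=0$ proves that $S$ is maximum. An augmentation lowers the slack of every set by one.

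We keep ordered binary trees $\T_0,\dots,\T_L$ whose nodes are subsets of $E$. They are the only data, other than $S$, passed from one search to the next. At first each tree consists of the root $E$ alone. The leaves of a tree are its \emph{cells}; they partition $E$ and are ordered from left to right. To \emph{split} a cell $Z$ by a set $X$ is to give it the left child $Z\cap X$ and the right child $Z\setminus X$. A cell of $\T_i$ will be split only when $\delta(X)<2^{i+1}$ and both children have at least $m$ elements. Therefore each tree has at most $H$ cells, and every set used for a split in $\T_i$ has slack less than $2^{i+1}$ at all later times.

\paragraph{Lists.} For each tree $\T_i$, every $u\in S\setminus Y$ has a list of at most $h$ out-neighbors. They lie outside $Y$ and in the same cell of $\T_i$ as $u$. An element that joins $Y$ is deleted from all lists. The \emph{load} of $v$ for $\T_i$ is the number of times $v$ has been inserted into a list for $\T_i$. Each search starts with empty lists and zero loads.

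To \emph{refill} a cell $Z$ of $\T_i$, call an arc $(u,v)$ \emph{eligible} if $u\in S$, both ends are in $Z\setminus Y$, and the list of $u$ has fewer than $h$ elements and does not contain $v$. As long as there is an eligible arc, choose one for which the load of $v$ is smallest and insert $v$ into the list of $u$. Afterwards every list in $Z$ either has $h$ elements or contains all out-neighbors of its owner in $Z\setminus Y$.

A refill is implemented as follows. The candidates are the elements of $Z\setminus(S\cup Y)$. Take a candidate $v$ of smallest load and use one query to test whether an eligible arc ends at $v$. If so, find one by binary search. If not, discard $v$; since lists only grow during a refill, no arc into $v$ can become eligible again. The cost is at most $|Z|$ queries plus $O(\log r)$ per insertion.

\paragraph{Rounds.} A search repeats the following \emph{round}.
\begin{enumerate}
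\item Compute $\delta(Y)$. If it is zero, return $S$. Otherwise the \emph{class} of the round is $i=\lfloor\log_2\delta(Y)\rfloor$, and the round uses $\T_i$ and its lists.
\item Split by $Y$ every cell $Z$ of $\T_i$ with $|Z\cap Y|\ge m$ and $|Z\setminus Y|\ge m$.
\item Visit the cells of $\T_i$ from right to left. In a cell $Z$, make the following \emph{pass}.
\begin{enumerate}
\item Add to $Y$ every $v\in Z\setminus(S\cup Y)$ that has an in-neighbor in $Y$.
\item Refill $Z$.
\item While some $u\in(Z\cap S)\setminus Y$ has an in-neighbor in $Y$, add to $Y$ both $u$ and the elements on its list.
\end{enumerate}
The pass is \emph{productive} if (c) adds at least $h$ elements. After each pass, if the round has added at least $m$ elements in total, it is \emph{interrupted} and a new round begins. Otherwise, make another pass in $Z$ if this pass was productive, and move to the next cell if it was not.
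\end{enumerate}
A round that gets through all cells is \emph{complete}. The splits in step 2 keep the lists valid, because a list and its owner lie outside $Y$ and so stay in one cell.

To implement (c), we mark the elements of $S$ that have an in-neighbor in $Y$. Whenever some $v\notin S$ joins $Y$, we find its unmarked out-neighbors one at a time by binary search and mark them. This takes $O(n+r\log r)$ queries per search. Step (a) takes at most $|Z|$ queries, plus $O(\log r)$ for the predecessor of each element it adds.

\paragraph{Augmentation.} When a sink is reached, the predecessors give an augmenting path with at most $2r+1$ elements. Only its first element is a source and only its last is a sink. As in~\cite{BBMN21}, we make it chordless with $O(r\log r)$ queries. First walk backward, jumping from each $v\notin S$ to its earliest in-neighbor on the path. This removes all chords that leave $S$. Then walk forward along the new path, jumping from each $v\notin S$ to its last out-neighbor on it. This removes all chords that enter $S$. We augment along the result and start the next search.

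\section{Number of queries}

Until the proofs of the theorems we consider a single search, so $S$ is fixed. Call a set \emph{closed} for a tree if it contains every source and no sink, and every arc leaving it goes from a cell to a cell strictly further right. A closed set stays closed when cells are split.

\begin{claim}\label{cl:complete}
At the end of a complete round of class $i$, the set $Y$ is closed for $\T_i$. It also contains every out-neighbor of the elements reached before the round.
\end{claim}
\begin{proof}
We show that no arc goes from $Y$ to $Z\setminus Y$ at the moment the round leaves a cell $Z$. Consider the last pass in $Z$, which is not productive. The loop in (c) has ended, so no such arc ends in $S$. Now let $(u,v)$ be an arc with $u\in S\cap Y$ and $v\in Z\setminus S$. If $u$ was in $Y$ before the pass, then $v\in Y$ after (a). Otherwise $u$ was added in (c). Its list had fewer than $h$ elements after (b), since all of them joined $Y$ during (c). So the list contained all out-neighbors of $u$ in $Z\setminus Y$, and again $v\in Y$.

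This proves the second statement. The first follows because, after leaving $Z$, the round adds elements only in cells to the left of $Z$.
\end{proof}

To bound the number of rounds, we need a measure of the arcs between two sets. For $U\subseteq S$, $V\subseteq E\setminus S$ and $j\in\{1,2\}$, let
\[
\lambda_j(U,V)=r_j\bigl((S\setminus U)\cup V\bigr)-|S\setminus U| .
\]
This is the linking function of~\cite{Schrijver79}. For $A,B\subseteq E$, let
\[
\rho(A,B)=\lambda_1(A\cap S,\,B\setminus S)+\lambda_2(B\cap S,\,A\setminus S).
\]

\begin{lemma}\label{lem:rho}
The function $\rho$ has the following properties.
\begin{enumerate}
\item[(i)] $\rho(X,E\setminus X)=\delta(X)$.
\item[(ii)] $\rho$ is nonnegative, and it is monotone and subadditive in each argument.
\item[(iii)] If $A\subseteq A'$ and $B\subseteq B'$, then $\rho(A',B)+\rho(A,B')\le\rho(A',B')+\rho(A,B)$.
\item[(iv)] If $A$ has no sink, $B$ has no source, and no arc goes from $A$ to $B$, then $\rho(A,B)=0$.
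\end{enumerate}
\end{lemma}
\begin{proof}
For (i), the two terms of $\rho(X,E\setminus X)$ are $r_1(E\setminus X)-|S\setminus X|$ and $r_2(X)-|S\cap X|$.

It suffices to prove (ii) and (iii) for each $\lambda_j$. As a function of $V$, it is the rank function of the contraction by $S\setminus U$, so it is nonnegative, monotone and subadditive. It is monotone in $U$ because removing one element lowers a rank by at most one. Submodularity of $r_j$ on the sets $(S\setminus U)\cup V$ and $(S\setminus U')\cup V'$ gives
\[
\lambda_j(U\cup U',V\cap V')+\lambda_j(U\cap U',V\cup V')\le\lambda_j(U,V)+\lambda_j(U',V').
\]
Taking $V=V'$ gives subadditivity in $U$. Taking $U\subseteq U'$ and $V\subseteq V'$ gives (iii).

For (iv), each $v\in B\setminus S$ forms a circuit with $S$ in the first matroid, and this circuit avoids $A\cap S$. So $S\setminus A$ spans $B\setminus S$, and the first term is zero. Likewise $S\setminus B$ spans $A\setminus S$ in the second matroid.
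\end{proof}

\begin{lemma}\label{lem:sum}
Let $Y_1\subseteq\dots\subseteq Y_q$ be closed for $\T_i$, and suppose that $Y_{t+1}$ contains every out-neighbor of $Y_t$ for all $t<q$. Then $\sum_{t=1}^q\delta(Y_t)\le2^{i+1}H$.
\end{lemma}
\begin{proof}
Let $Y$ be closed. If $Z$ is a cell, then $\rho(Z\cap Y,Z\setminus Y)=0$ by (iv). If $Z$ has left child $A_Z$ and right child $B_Z$, then $\rho(B_Z\cap Y,A_Z\setminus Y)=0$ by (iv), so subadditivity gives
\[
\rho(Z\cap Y,Z\setminus Y)\le\rho(A_Z\cap Y,A_Z\setminus Y)+\rho(B_Z\cap Y,B_Z\setminus Y)+\rho(A_Z\cap Y,B_Z\setminus Y).
\]
Expanding from the root and using (i), we obtain
\begin{equation}\label{eq:nodes}
\delta(Y)\le\sum_{Z\text{ internal}}\rho(A_Z\cap Y,B_Z\setminus Y).
\end{equation}

Now fix an internal node, with children $A$ and $B$, and let $X$ be the set that split it. Put $Y_0=\emptyset$. By (iv), $\rho(A\cap Y_{t-1},B\setminus Y_t)=0$ for $1\le t\le q$. Applying (iii) to $A\cap Y_{t-1}\subseteq A\cap Y_t$ and $B\setminus Y_t\subseteq B$ therefore gives
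\[
\rho(A\cap Y_t,B\setminus Y_t)\le\rho(A\cap Y_t,B)-\rho(A\cap Y_{t-1},B).
\]
The right sides telescope, and their sum is at most $\rho(A,B)\le\rho(X,E\setminus X)=\delta(X)<2^{i+1}$. There are fewer than $H$ internal nodes, so the lemma follows by summing \eqref{eq:nodes} over $Y_1,\dots,Y_q$.
\end{proof}

\begin{claim}\label{cl:rounds}
A search has $O(H\log r)$ rounds.
\end{claim}
\begin{proof}
Suppose that $R$ rounds get past step 1, and let their classes be $i_1,\dots,i_R$. We bound the sum of $1+i_{t+1}-i_t$ over $t<R$.

An interrupted round adds at least $m=n/H$ elements. So there are at most $H$ of them, and each contributes at most $L+1$.

Next fix $i$, and consider the complete rounds $t<R$ of class $i$. By Claim~\ref{cl:complete}, the sets reached at their ends satisfy the hypothesis of Lemma~\ref{lem:sum}, with $\T_i$ taken as it is in round $R$. The set at the end of round $t$ has slack at least $2^{i_{t+1}}$. Since $1+x\le2^x$ for every integer $x$, these rounds contribute
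\[
\sum_t(1+i_{t+1}-i)\le\sum_t2^{i_{t+1}-i}\le2H .
\]
Adding up over the $L+1$ classes and the interrupted rounds gives $R-1+i_R-i_1\le3H(L+1)$. Hence $R\le(3H+1)(L+1)$.
\end{proof}

\begin{claim}\label{cl:passes}
In one search, each node $Z$ of a tree $\T_i$ receives at most $4\tau$ productive passes.
\end{claim}
\begin{proof}
After step 2 of a round of class $i$, every cell $Z$ of $\T_i$ has $|Z\cap Y|<m$ or $|Z\setminus Y|<m$. A productive pass in $Z$ moves at least $h$ elements of $Z$ into $Y$. So the rounds that begin with $|Z\setminus Y|<m$ make at most $m/h$ productive passes in $Z$ altogether.

Among the rounds of class $i$ that begin with $|Z\cap Y|<m$, consider the last. At most $m/h$ productive passes in $Z$ precede it. It makes at most $m/h+1$ itself, because it is interrupted once it has added $m$ elements. The total is at most $3m/h+1\le4\tau$.
\end{proof}

It remains to count insertions. The idea is that, for most insertions, the new element stays in the list much longer than the element it replaces.

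\begin{claim}\label{cl:insert}
In one search, the lists for a tree $\T_i$ receive $O(rh\log^3r+n\log r)$ insertions.
\end{claim}
\begin{proof}
Number the refills for $\T_i$ as $1,\dots,N-1$; we may assume $N\ge2$. Put $K=\log_2N$. A search has at most $n/h\le r$ productive passes, and each round has at most $H$ other passes. So $K=O(\log r)$ by Claim~\ref{cl:rounds}.

Let $c_v$ be the final load of $v$, so that the number of insertions is $Q=\sum_vc_v$. No list receives $v$ twice, so $c_v\le r$. Write $(v,\ell)$ for the $\ell$th insertion of $v$, and $t_v(\ell)$ for the refill in which it happens. Let $f_v$ be the first refill after $v$ joins $Y$, or $N$ if there is none. Define
\[
a_v(\ell)=\log_2\bigl(f_v-t_v(\ell)\bigr)\quad\text{for }1\le\ell\le c_v,\qquad a_v(\ell)=K\quad\text{for }\ell\le0 .
\]
The function $a_v$ is nonincreasing and takes values in $[0,K]$.

Regard each list as $h$ slots, so there are at most $rh$ slots. Consider two consecutive insertions $(v,\ell)$ and $(w,\ell')$ into one slot of the list of $u$. The slot became free because $v$ joined $Y$, so $f_v\le t_w(\ell')$.

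When $(v,\ell)$ was made, the arc $(u,w)$ was eligible too. Indeed, $Y$ only grows, cells only shrink, and $w$ was not on the list then, since it could have left only by joining $Y$. By the greedy rule, $w$ had load at least $\ell-1$ at that moment. Hence $\ell'\ge\ell$, and $t_w(\ell-1)\le t_v(\ell)$ if $\ell>1$. It follows that
\[
2^{a_v(\ell)}+2^{a_w(\ell')}=\bigl(f_v-t_v(\ell)\bigr)+\bigl(f_w-t_w(\ell')\bigr)\le f_w-t_v(\ell)\le2^{a_w(\ell-1)} .
\]
By the inequality of arithmetic and geometric means, $a_v(\ell)+a_w(\ell')+2\le2a_w(\ell-1)$. Equivalently,
\begin{equation}\label{eq:pair}
2\le\bigl[a_w(\ell')-a_v(\ell)\bigr]+2\bigl[a_w(\ell-1)-a_w(\ell')\bigr].
\end{equation}

We sum \eqref{eq:pair} over all such consecutive pairs, of which there are at least $Q-rh$. The first bracket telescopes to at most $K$ per slot. For the second bracket, let $\eta=1/(2K)$ and call a pair a \emph{jump} if $\ell'>(1+\eta)\ell$. Along one slot the values $\ell$ are nondecreasing and lie in $[1,r]$. So a slot has at most $J=\log_{1+\eta}r=O(K\log r)$ jumps, and the second bracket is at most $K$ for each.

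If a pair is not a jump, then $\ell-1\ge\ell'-g_w$, where $g_w=\lfloor\eta c_w\rfloor+1$. Each insertion is the second member of at most one pair. So the second brackets of these pairs add up to at most
\[
\sum_w\sum_{\ell'=1}^{c_w}\bigl[a_w(\ell'-g_w)-a_w(\ell')\bigr]\le\sum_wg_wK\le(\eta Q+n)K=Q/2+nK .
\]
Altogether $2(Q-rh)\le rhK+2rhJK+Q+2nK$. This gives $Q=O(rh\log^3r+n\log r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:last}]
By Claim~\ref{cl:rounds} every search ends, either with an augmentation or with a set of slack zero. So there are at most $k+1$ searches, and the last one returns a maximum set. The queries of one search are as follows.
\begin{itemize}
\item Sources, sinks, marks, predecessors and the removal of chords take $O(n\log r)$ queries.
\item Insertions cost $O(\log r)$ queries each. By Claim~\ref{cl:insert} and $rh\le2n\tau$, they take $O(n\tau\log^5r)$ queries over all $L+1$ trees.
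\item Apart from these, a pass in $Z$ takes $O(|Z|)$ queries. A round computes one slack and makes at most one unproductive pass per cell, which costs $O(n)$. By Claim~\ref{cl:rounds} this is $O(nH\log r)$ in total.
\item Suppose that the search makes $s$ splits in all trees together. The nodes that are cells at some time during the search have total size at most $(L+1+s)n$. By Claim~\ref{cl:passes}, the productive passes take $O((L+1+s)n\tau)$ queries.
\end{itemize}
All searches together make fewer than $(L+1)H\le(L+1)k$ splits. The total number of queries is therefore $O(nk(H+\tau)\log^5r)$. Finally, $kH\le2kr^{1/3}$ and $k\tau\le\sqrt{rk}+kr^{1/3}$.
\end{proof}

The bound for a single search does not use the assumption $p-|S|\le k$. With $H=1$ there are no splits, and one search augments any $S$, or proves it maximum, with $O(n\sqrt r\log^5r)$ queries.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
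Compute $r$ greedily with $O(n)$ queries. Lemma~\ref{lem:approx} with $\varepsilon=r^{-1/3}$ gives a set $S$ with $p-|S|\le r^{2/3}$. Next apply Lemma~\ref{lem:middle} with $d=r^{2/3}+2$. By Lemma~\ref{lem:short}, we then have $p-|S|\le2r^{1/3}$. These two stages take $O(nr^{2/3}\log r)$ queries. Theorem~\ref{thm:last} with $k=\lceil2r^{1/3}\rceil$ finishes with $O(nr^{2/3}\log^5r)$ more.
\end{proof}

\end{document}
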